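\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{assumption}[proposition]{Assumption}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title[Soliton resolution with a shallow potential well]{Soliton resolution for the defocusing cubic Schr\"odinger equation on the line with a shallow potential well}
\author{Claude}
\date{Autonomous unpublished manuscript}

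\begin{document}

\begin{abstract}
We study the equation $iu_t+u_{xx}=Vu+2|u|^2u$ on the line, where $V$ is a weak, compactly supported potential with negative integral. We prove that every solution in $H^1(\RR)$ converges uniformly, up to a phase, to a single ground state or to zero. The data may be arbitrarily large, and neither the data nor the potential need be symmetric. The main ingredient holds for bounded compactly supported potentials of any size: almost every function in a bounded invariant ensemble satisfies the sharp bound $|u_x|+|u|^2\le 2/d^2$ at distance $d$ from an interval containing the support of $V$. This bound is derived from the Lax pair on the two half-lines where $V$ vanishes.
\end{abstract}

\maketitle

\section{Introduction}

The defocusing nonlinear Schr\"odinger (NLS) equation with a potential,
\begin{equation}\label{NLS}
iu_t+u_{xx}=V(x)u+2|u|^2u,\qquad x\in\RR,
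\end{equation}
describes an elongated Bose--Einstein condensate in a trap, or light in a waveguide with a defect. When $V=0$ it is completely integrable and its solutions disperse. A potential well breaks the integrability and supports standing waves $e^{i\omega t}Q(x)$, see \cite{RW}. The soliton resolution conjecture predicts that every solution of finite energy eventually consists of one standing wave and dispersing radiation. Tao \cite{T} discusses this conjecture for defocusing equations with compactly supported potentials, and constructs a compact attractor for radial solutions in high dimensions. In one dimension it is also an instance of Deift's problem of perturbing an integrable equation in the presence of solitons \cite[Problem 7]{D}.

For small solutions of \eqref{NLS}, convergence to a standing wave was proved under spectral assumptions by Chen \cite{Ch}, who also describes the radiation, and by Cuccagna and Maeda \cite{CM1,CM2}. For large data, Soffer and Stewart \cite{SS} show that solutions of the mass-supercritical analogue of \eqref{NLS} split into a free wave and a weakly localized part, but this part is not identified. In three dimensions, Nakanishi \cite{N} treats radial solutions of small mass. The perturbative inverse scattering method of \cite{DZ,CLT} allows large data but concerns problems without solitons. Large solitons have been handled for a delta potential and even data, where the problem reduces to an integrable Robin problem on a half-line; see Deift and Park \cite{DP} for the focusing case and Lee and Lenells \cite{LL} for the defocusing case.

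In this paper we prove resolution into a standing wave and a uniformly decaying remainder for all $H^1$ solutions of \eqref{NLS} when the well is shallow. We know of no earlier result in the literature that identifies the limit of all large solutions of \eqref{NLS} for a potential with a bound state.

\subsection{Description of main results}
Theorem \ref{th:bound} is a universal pointwise bound for statistically stationary solutions. It holds for every bounded potential of compact support. Theorem \ref{th:rigid} says that, for a shallow well, all such solutions are ground states or zero. Theorem \ref{th:main} gives the long-time behavior of an arbitrary solution. It applies in particular to $V=\lambda W$, where $W$ is any bounded, compactly supported function with $\int W<0$ and $\lambda>0$ is small. The smallness of $\lambda$ does not depend on the data.

A shallow well is not a small perturbation of the long-time dynamics. The scaling of \eqref{NLS} turns it into a narrow well of unit strength, whose ground states range from the linear regime to a fully nonlinear state with algebraic decay.

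\subsection{Methods}
We follow the compactness and rigidity strategy of \cite{KM,T}, but prove rigidity only for invariant measures. This lets us treat $i\partial_t$ as a self-adjoint operator.

Outside the support of $V$ the equation has a Lax pair, and we use the half-line spectral functions $a$ and $b$ of the unified transform method \cite{FIS}. Their time evolution involves unknown boundary values. These enter the equation for the reflection coefficient only through a term that is analytic in a half-plane, so Cauchy's theorem removes them. This is the classical fact that the Marchenko kernel solves the free equation \cite{ZS}. For a stationary solution the kernel can contain only evanescent waves, a conclusion similar in spirit to Remling's theorem \cite{R}. A differential expression in the kernel is then a time average with a positive weight. Since the reflection coefficient is bounded by one, Theorem \ref{th:bound} follows.

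The proof of Theorem \ref{th:rigid} combines two virial estimates, one for the odd part of $u$ and one for a Darboux-type transform $u_x+\alpha u$. Virial estimates after a Darboux transformation are used near a soliton in \cite{KMM,CM2}. Here $\alpha$ depends nonlinearly on $u$; its leading part comes from the scalar Lax operator of NLS in the constrained KP hierarchy \cite{Che}. The explicit constant in Theorem \ref{th:bound} makes the estimates coercive without any closeness to a soliton.

To pass from invariant measures to all large times, we use exterior Morawetz and interaction Morawetz estimates as in \cite{SS} (see also \cite{PV}). We also use a local smoothing estimate obtained from a microscopic conservation law, an idea taken from \cite{HKV}.

\subsection{Organization of the paper}
Section \ref{sec:main} contains the statements. Section \ref{sec:spec} treats the spectral functions. Theorems \ref{th:bound}, \ref{th:rigid} and \ref{th:main} are proved in Sections \ref{sec:bound}, \ref{sec:rigid} and \ref{sec:asym}. The local smoothing estimate is proved in Appendix \ref{app}.

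\subsection{Notation}
\begin{enumerate}[$-$]
\item $V$ is always real, bounded, and supported in $[-L,L]$.
\item $n=|u|^2$ and $j=\im(\bar uu_x)$, so that $n_t=-2j_x$.
\item $M(u)=\int n\,dx$ and $E(u)=\int(|u_x|^2+Vn+n^2)\,dx$.
\item $A\lesssim B$ means $A\le CB$, and $\|\cdot\|$ is the norm of $L^2(\RR)$.
\end{enumerate}

\subsection{Solutions, ground states and stationary measures}
We use the standard Cauchy theory \cite{C}. Equation \eqref{NLS} defines a continuous global flow on $H^1(\RR)$ which conserves $M$ and $E$, so orbits are bounded. Data in $H^2$ give solutions in $C(\RR;H^2)\cap C^1(\RR;L^2)$. Solutions are unique in $L^\infty_{\rm loc}(\RR;H^1)$. By the Arzel\`a--Ascoli theorem, the flow is therefore also weakly continuous on bounded subsets of $H^1$.

\begin{definition}
A \emph{ground state} of frequency $\omega$ is a positive solution $Q\in H^1(\RR)$ of $Q''=(V+\omega+2Q^2)Q$. We let $\mathcal G$ consist of $0$ and all $e^{i\theta}Q$, where $Q$ is a ground state and $\theta\in\RR$.
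\end{definition}

Sturm's comparison theorem gives $\omega\ge0$. For $u\in H^1$,
\begin{equation}\label{var}
(E+\omega M)(u)-(E+\omega M)(Q)\ge\int Q^2|(u/Q)_x|^2+(n-Q^2)^2\,dx.
\end{equation}
Indeed, integration by parts gives equality for $u\in C_c^\infty$, and Fatou's lemma gives the general case. We record two consequences.
\begin{enumerate}[(G1)]
\item If $U\in\mathcal G$, $M(u)=M(U)$ and $E(u)\le E(U)$, then $u=e^{i\theta}U$.
\item An element of $\mathcal G$ is determined up to phase by its energy.
\end{enumerate}
For (G2), take $u=0$ in \eqref{var} to get $E(Q)<0$. If two distinct ground states had the same energy, \eqref{var} would show that each has larger mass than the other.

\begin{definition}
A \emph{stationary measure} is a Borel probability measure $\PP$ on $H^1(\RR)$ with bounded support which is invariant under the flow. Its expectation is denoted by $\EE$.
\end{definition}

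We will often use the virial identity. If $f\in L^2_{\rm loc}(\RR;H^1)$ solves $if_t+f_{xx}=F\in L^2_{\rm loc}(\RR;L^2)$ and $\phi\in W^{2,\infty}(\RR)$ is real, then
\begin{equation}\label{virial}
\frac d{dt}\int\phi\,\im(\bar ff_x)=\int2\phi'|f_x|^2+\phi''\re(\bar ff_x)+\re\big(\bar F(2\phi f_x+\phi'f)\big)
\end{equation}
in the sense of distributions. This follows by mollifying in $x$. If $f$ and $F$ are functions of $u(t)$, $\PP$ is stationary and $\EE(\|f\|_{H^1}^2+\|F\|^2)<\infty$, then the right-hand side has expectation zero. For $f=u$ and smooth $\phi$ vanishing on $[-L,L]$, the identity reads
\begin{equation}\label{virialu}
\frac d{dt}\int\phi j=\int\phi'T,\qquad T:=2|u_x|^2+n^2-\tfrac12n_{xx}.
\end{equation}

\section{Main results}\label{sec:main}

\subsection{A universal bound}

\begin{theorem}[Bound outside the potential]\label{th:bound}
Let $\PP$ be a stationary measure. Then $\PP$-almost every $u$ satisfies, for almost every $|x|>L$,
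\begin{equation}\label{bound}
|u_x(x)|+|u(x)|^2\le\frac2{(|x|-L)^2},\qquad|u(x)|\le\frac1{|x|-L}.
\end{equation}
\end{theorem}
\begin{proof}See Section \ref{sec:bound}.\end{proof}

\begin{remark}
Both bounds are sharp. Given $L'<L$, choose a smooth positive $Q$ equal to $(|x|-L')^{-1}$ for $|x|\ge L$. It is a time-independent solution for $V=Q''/Q-2Q^2$.
\end{remark}

\subsection{Shallow wells}
Fix $K\ge1$. The proof of Theorem \ref{th:rigid} determines a number $\eps_0(K)>0$.

\begin{assumption}\label{ass}
The number $q:=-\frac12\int V\,dx$ is positive, $L\|V\|_{L^\infty}\le Kq$, and $Lq\le\eps_0(K)$.
\end{assumption}

\begin{theorem}[Rigidity]\label{th:rigid}
Under Assumption \ref{ass}, every stationary measure is concentrated on $\mathcal G$.
\end{theorem}
\begin{proof}See Section \ref{sec:rigid}.\end{proof}

\begin{theorem}[Soliton resolution]\label{th:main}
Suppose that Assumption \ref{ass} holds, and let $u$ be the solution of \eqref{NLS} with data $u_0\in H^1(\RR)$. There are a function $Q_+$, which is a ground state or zero, and a real $C^1$ function $\theta$ such that, for every $R>0$,
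\[
\|u(t)-e^{i\theta(t)}Q_+\|_{L^\infty(\RR)}+\|u(t)-e^{i\theta(t)}Q_+\|_{H^1(-R,R)}\to0,\qquad t\to+\infty.
\]
If $Q_+\ne0$, then $\theta'(t)$ tends to the frequency of $Q_+$.
\end{theorem}
\begin{proof}See Section \ref{sec:asym}.\end{proof}

\begin{corollary}[Asymptotic stability]
Under Assumption \ref{ass}, every ground state $Q$ is asymptotically stable, including one of frequency $\omega=0$. More precisely, the limit $Q_+$ in Theorem \ref{th:main} satisfies
\[
\|Q_+^2-Q^2\|^2\le(E+\omega M)(u_0)-(E+\omega M)(Q).
\]
\end{corollary}
\begin{proof}Apply \eqref{var} to $u(t)$ and use Fatou's lemma.\end{proof}

\begin{remark}
The remainder in Theorem \ref{th:main} tends to zero in $L^p(\RR)$ for all $p>2$. We do not obtain a rate of decay or a modified scattering formula for it.
\end{remark}

\section{Properties of the spectral functions}\label{sec:spec}

In this section and the next we translate $x$ so that $V=0$ for $x\ge0$. With the spectral parameter $z$ in the right half-plane, the Lax pair is
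\begin{gather}
b_x=zb+ua,\qquad a_x=\bar ub,\label{laxx}\\
b_t=i(z^2-n)b+i(zu+u_x)a,\qquad a_t=i(z\bar u-\bar u_x)b+ina.\label{laxt}
\end{gather}

\begin{lemma}\label{lem:jost}
For $u\in H^1$ and $\re z>0$, the system \eqref{laxx} has a unique solution with $(a,b)\to(1,0)$ as $x\to+\infty$. It is analytic in $z$, and $|a|^2-|b|^2\ge1$. If $u$ solves \eqref{NLS}, then for almost every $x>0$ the system \eqref{laxt} holds for all such $z$.
\end{lemma}
\begin{proof}
The equations $b=-\int_x^\infty e^{z(x-x')}ua\,dx'$ and $a=1-\int_x^\infty\bar ub\,dx'$ define a contraction for $a\in L^\infty(X,\infty)$ as soon as $\int_X^\infty n<\re z$. This gives existence, uniqueness, analyticity, and smooth dependence on $u\in L^2$. The inequality follows from $(|a|^2-|b|^2)_x=-2|b|^2\re z$.

For an $H^2$ solution, the difference of the two sides of \eqref{laxt} solves \eqref{laxx} for $x>0$ and tends to zero as $x\to\infty$. Hence it vanishes. By approximation, the time-integrated form of \eqref{laxt} holds for $H^1$ solutions as an identity in $L^2_{\rm loc}(dx)$.
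\end{proof}

For general $u\in H^1$, the function $a$ can grow very fast as $z\to0$. The next two lemmas show that this does not happen for a stationary measure. Fix $\delta=1/100$.

\begin{lemma}\label{lem:decay}
For a stationary measure, almost surely,
\begin{equation}\label{decay}
\int_X^\infty|u_x|\,dx=O(X^{\delta-1}),\qquad\limsup_{X\to\infty}\frac1{\log X}\int_0^X|u|\,dx\le\sqrt{10/3}.
\end{equation}
\end{lemma}
\begin{proof}
Take expectations in \eqref{virialu} with $\phi'=\chi(x/X)^4$, where $\chi\in C_c^\infty(0,\infty)$ equals one on $[1,2]$. Since $\phi'''n\le\phi'n^2+(\phi''')^2/(4\phi')$, we obtain
\begin{equation}\label{meandecay}
\EE\int_X^\infty(|u_x|^2+n^2)\lesssim X^{-3},\qquad\EE\int_X^\infty n\lesssim X^{-1}.
\end{equation}
Thus $\int_1^\infty x^{3-2\delta}|u_x|^2<\infty$ almost surely, which gives the first assertion.

For the second, let $0\le\chi\le1$ now equal one on $[0,1]$ and be supported in $[-\frac1{20},\frac{21}{20}]$. For a large constant $d$ and $l\ge1$, put
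\[
X_l=e^{dl},\qquad\zeta_l(x)=\chi(d^{-1}\log x-l)^4,\qquad m_l=\Big(\int x\zeta_ln\,dx\Big)^{1/2}.
\]
Then $\int_{X_l}^{X_{l+1}}|u|\le\sqrt d\,m_l$. Let $P_l=\int\phi j$, where $\phi(x)=\int_0^xs^3\zeta_l(s)ds$ for $x>0$ and $\phi=0$ otherwise. With $Y=x^2n$, \eqref{virialu} gives
\[
P_l'\ge\int\big(\chi^4(Y^2-3Y)-Cd^{-1}\chi^2Y\big)\frac{dx}x\ge3m_l^2-9.9d-C\ge3m_l^2-10d.
\]
Here we wrote $Y^2-3Y=(Y-3)^2+3(Y-3)$ and absorbed the error in the square.

Let $\bar m_l(t)$ be the average of $m_l$ over $[t,t+T_l]$, where $T_l=l^2X_l^2$. By \eqref{meandecay}, $\EE|P_l|\lesssim X_l^2$. Hence $\bar m_l^2\le10d/3+e_l$ with $\EE|e_l|\lesssim l^{-2}$, and almost surely
\begin{equation}\label{mbar}
\limsup_{l\to\infty}\bar m_l\le\sqrt{10d/3}.
\end{equation}

The differences $\tilde m_l=m_l-\bar m_l$ are almost orthogonal in $L^2(\PP)$. Indeed, \eqref{meandecay} and $n_t=-2j_x$ give $\EE m_l^2\lesssim1$ and $\EE|m_l'|^2\lesssim X_l^{-4}$. Also, $\tilde m_i$ is the time derivative of $-\int_0^{T_i}(1-s/T_i)m_i(t+s)ds$. Integrating by parts in time, we find
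\[
|\EE\tilde m_i\tilde m_l|\lesssim\min(1,i^2e^{-2d(l-i)}),\qquad i\le l.
\]
Therefore $\EE|\sum_{l\le N}\tilde m_l|^2\lesssim N\log N$. By the Borel--Cantelli lemma, the sum is almost surely $o(N)$ as $N$ runs through the squares. Since $\sum_{l\le N}m_l$ increases with $N$, \eqref{mbar} gives $\limsup N^{-1}\sum_{l\le N}m_l\le\sqrt{10d/3}$. This proves the second assertion.
\end{proof}

\begin{lemma}\label{lem:boundary}
If $u\in H^1$ satisfies \eqref{decay}, then $a$ and $b$ extend continuously to $\re z\ge0$, $z\ne0$, and
\begin{equation}\label{growth}
|a|+|b|\lesssim1+|z|^{-19/10},\qquad x\ge0.
\end{equation}
On the imaginary axis $|a|^2-|b|^2=1$, and $zb\to-u$ pointwise and boundedly in $x\ge0$ as $|z|\to\infty$.
\end{lemma}
\begin{proof}
After an integration by parts, the integral equations become
\[
a=1-\int_x^\infty\bar ub\,dx',\qquad zb=-ua-\int_x^\infty e^{z(x-x')}(u_xa+nb)\,dx'.
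\]
By \eqref{decay}, $|u|\lesssim x^{\delta-1}$. Use the norm $\sup|a|+c\sup x^{1-\delta}|zb|$ on $[X,\infty)$, with $c$ small. The equations define a contraction, uniformly for $\re z\ge0$, if $X^{2\delta-1}/|z|$ is small. So $a$ and $b$ are bounded for $x\ge X:=C(1+|z|^{-1/(1-2\delta)})$. On $[0,X]$, Gronwall's inequality gives the bound $C\exp\int_0^X|u|$. This implies \eqref{growth}, because $\sqrt{10/3}/(1-2\delta)<19/10$. The quantity $|a|^2-|b|^2$ is independent of $x$ when $\re z=0$. The last assertion follows from $a=1+O(1/z)$ and the Riemann--Lebesgue lemma.
\end{proof}

\section{Proof of Theorem \ref{th:bound}}\label{sec:bound}

Let $\PP$ be stationary. In this section, integrals without a specified variable are taken over $z=ik$, $k\in\RR$, with respect to $dk$. On this axis define $r=-\bar b/a$. Then $|r|\le1$, and \eqref{laxx}--\eqref{laxt} give
\begin{equation}\label{req}
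r_x=-zr-\frac{\bar u}{a^2},\qquad ir_t=z^2r+\frac{z\bar u-\bar u_x}{a^2}.
\end{equation}
Fix a point $\xi>0$ at which \eqref{laxt} holds almost surely. Almost every $\xi$ has this property. Since \eqref{laxt} is polynomial in $z$, the boundary values of $a$ and $b$ at $x=\xi$ exist for all times. Write $r^t$ for $r$ at the point $\xi$ and time $t$.

\subsection{A mean value formula}
Define
\[
p(z)=1+z+\tfrac12z^2+\tfrac18z^3,\qquad g(z)=p(z)e^{-z}=1+O(z^3).
\]

\begin{lemma}\label{lem:mu}
There is a symmetric probability measure $\mu$ on $\RR$ with $\int e^{i\lambda\tau}d\mu(\tau)=g(|\lambda|^{1/2})$. It satisfies $\int\min(1,\tau^2k^4)\,d\mu(\tau)\lesssim|k|^3$.
\end{lemma}
\begin{proof}
For $s>0$ we have
\[
\frac{dg(s)}{d(s^3)}=-\frac{(1+s)e^{-s}}{24},\qquad\frac{d\big((1+s)e^{-s}\big)}{d(s^2)}=-\frac{e^{-s}}2.
\]
Complete monotonicity is preserved by composition with a power of exponent in $(0,1)$. So $e^{-s}$, and hence $(1+s)e^{-s}$, is completely monotone as a function of $s^2$, and therefore also of $s^3$. Thus $g$ is completely monotone in $s^3$. By Bernstein's theorem, $g(|\lambda|^{1/2})$ is an average of the functions $e^{-c|\lambda|^{3/2}}$, which are characteristic functions of symmetric stable laws. The estimate follows from $1-g(s)\lesssim s^3$ and $\min(1,\tau^2k^4)\lesssim k^{-2}\int_0^{k^2}(1-\cos\lambda\tau)d\lambda$.
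\end{proof}

Let $\mathcal H$ be the space of functions that are analytic for $\re z>0$, continuous for $\re z\ge0$, and $O(|z|^{-7})$ at infinity. Put $\ell_t(h)=\int r^th$. Since $a^{-2}$ is bounded and analytic, Cauchy's theorem removes the last term in \eqref{req}. For $h\in\mathcal H$ we get
\begin{equation}\label{free}
i\partial_t\ell_t(h)=\ell_t(z^2h),\qquad\partial_t^2\ell_t(h)=-\ell_t(z^4h).
\end{equation}
Set $\Delta_\tau(h)=\frac12(\ell_\tau(h)+\ell_{-\tau}(h))-\ell_0(h)$.

\begin{lemma}\label{lem:mean}
Almost surely, for all $h\in\mathcal H$,
\begin{equation}\label{mean}
\int\Delta_\tau(h)\,d\mu(\tau)=\ell_0((g-1)h),\qquad|\Delta_\tau(h)|\lesssim\int\min(1,\tau^2k^4)|h|.
\end{equation}
\end{lemma}
\begin{proof}
The flow acts on $L^2(\PP)$ as a strongly continuous unitary group $e^{-itD}$. For fixed $h$, consider $F(s)=\ell_0(e^{-sz}h)\in L^2(\PP)$, $s\ge0$. By \eqref{free}, $F''=DF$. By the Riemann--Lebesgue lemma and dominated convergence, $F$ and $F'$ tend to zero as $s\to\infty$.

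Project onto bounded spectral subspaces of $D$. Where $D\le0$, the quantity $\|F'\|^2_{L^2(\PP)}+\||D|^{1/2}F\|^2_{L^2(\PP)}$ is constant, hence zero, and so $F=0$. Where $D>0$, the bounded function $F_1=F'+D^{1/2}F$ solves $F_1'=D^{1/2}F_1$, and so $F_1=0$. Thus $F(s)=e^{-s|D|^{1/2}}F(0)$, and
\[
\ell_0(gh)=p(-\partial_s)F(1)=g(|D|^{1/2})F(0)=\int\ell_\tau(h)\,d\mu(\tau).
\]
The null set can be chosen independent of $h$, because $\mathcal H$ is separable in the norm $\int(1+|k|)^3|h|$.

By $|r|\le1$ and \eqref{free}, $|\Delta_\tau(h)|$ is bounded by both $2\int|h|$ and $\tau^2\int k^4|h|$. The function $\beta(z)=(1+z)^{-7}\sum_{l=4}^7\binom7lz^l$ is $O(z^4)$ at zero and $1+O(z^{-4})$ at infinity. Apply the first bound to $\beta(|\tau|^{1/2}z)h$ and the second to $(1-\beta(|\tau|^{1/2}z))h$.
\end{proof}

\subsection{Choice of the test function}
From now on all functions are evaluated at $t=0$, except $r^{\pm\tau}$. A subscript $1$ denotes evaluation at $x=\xi+1$. Put
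\[
\psi=a_1-b_1,\qquad\eta=\frac\psi{1+z/2},\qquad\Pi(z)=\frac{p(z)}{(1+z/2)^2}=\frac z2+\frac1{1+z/2}.
\]
On the imaginary axis,
\begin{equation}\label{Pi}
|\psi|^2\re\Pi=|\eta|^2,\qquad\im\Pi=\frac k2-\frac{2k}{4+k^2}=\frac{k^3}{2(4+k^2)}.
\end{equation}
By \eqref{growth}, $\min(1,|k|^3)|\eta|^2$ is integrable. From $|a|^2-|b|^2=1$ and \eqref{req},
\[
\psi r_1=\bar\psi-\frac1{a_1},\qquad e^{-z}r^0=r_1+I,\qquad I:=\int_\xi^{\xi+1}e^{z(x-\xi-1)}\frac{\bar u}{a^2}\,dx.
\]
Therefore
\begin{equation}\label{key}
(g-1)\eta^2r^0=\Phi+i|\psi|^2\im\Pi+\mathcal A,
\end{equation}
where $\Phi=|\eta|^2-\eta^2r^0$ and $\mathcal A=\Pi(\psi^2I-\psi/a_1)$. Since $|\partial_x\log a|\le|u|$ and $|\psi|\le2|a_1|$, the function $\mathcal A$ is analytic and $O(1+|z|)$ in the right half-plane. In particular, \eqref{key} shows that $\Phi$ is integrable near $k=0$. It is also integrable at infinity.

Let $\chi_Z=(1+z/Z)^{-5}$. Apply \eqref{mean} to $h=(z/(z+\sigma))^4\chi_Z\eta^2$, which lies in $\mathcal H$ by \eqref{growth}, and let $\sigma\downarrow0$. To justify the limit, fix $\tau$ and let $|k|\le1$. By \eqref{laxt}, $|\partial_t\log a|\le|u|+|u_x|+n$ at $x=\xi$. So \eqref{req} gives
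\[
r^{\pm\tau}=e^{\pm ik^2\tau}r^0+O_\tau(|a_1|^{-2}).
\]
Hence $\eta^2(r^\tau+r^{-\tau}-2r^0)$ is integrable in $k$. The estimate in \eqref{mean} and Lemma \ref{lem:mu} provide a $\mu$-integrable majorant in $\tau$, independent of $\sigma$ and $Z$. Since $\int\chi_Z\mathcal A=0$, the real part of the resulting identity is
\[
\int\kappa_Z|\psi|^2=\re\int\Big[\int\chi_Z\eta^2\Big(\frac{r^\tau+r^{-\tau}}2-r^0\Big)\Big]d\mu(\tau)-\re\int\chi_Z\Phi,
\]
where $\kappa_Z=-\im\chi_Z\,\im\Pi$. The right-hand side is bounded uniformly in $Z$ and locally uniformly in $\xi$. By dominated convergence and $|r^{\pm\tau}|\le1$,
\begin{equation}\label{sign}
\lim_{Z\to\infty}\int\kappa_Z|\psi|^2=\int\Big[\int\Big(\re\Big(\eta^2\,\frac{r^\tau+r^{-\tau}}2\Big)-|\eta|^2\Big)\Big]d\mu(\tau)\le0.
\end{equation}

\subsection{End of the proof}
By Fubini's theorem, almost surely \eqref{sign} holds for almost every $\xi>0$. Integrate it against $\vartheta(x)$, $x=\xi+1$, where $0\le\vartheta\in C_c^\infty(1,\infty)$ has integral one. On the axis, $|\psi|^2=1+2|b|^2-2\re W$ with $W=a\bar b$, and \eqref{laxx} gives $zW=\bar u(1+2|b|^2)-W_x$. We use this relation repeatedly, moving derivatives onto $\vartheta$, and apply Lemma \ref{lem:boundary}. The part of $\int\vartheta|\psi|^2dx$ that is even in $k$ is then
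\[
1+\frac c{k^2}+o(k^{-2})\quad\text{as }|k|\to\infty,\qquad c=2\int\vartheta\,(n-\re u_x)\,dx.
\]
The kernel $\kappa_Z$ is even. It is $O(k^4/Z)$ for bounded $k$, and $\int k^{-2}|\kappa_Z|\lesssim1$. By Cauchy's theorem, $\int k\im\chi_Z=0$ and $\int k^{-1}\im\chi_Z=-\pi$. With \eqref{Pi} this gives
\[
\int\kappa_Z\to-2\pi,\qquad\int k^{-2}\kappa_Z\to\frac\pi2.
\]
So \eqref{sign} implies $c\le4$. That is, $n-\re u_x\le2$ for almost every $x>1$.

Apply this to the images of $\PP$ under $u\mapsto e^{i\theta}\lambda u(\lambda\,\cdot)$, with $\theta$ and $\lambda>0$ rational. These are stationary measures for rescaled potentials. We obtain $n+|u_x|\le2/x^2$ for almost every $x>0$. It follows that $(|u|-1/x)_x\ge|u|^2-1/x^2$. If $|u|-1/x$ were positive at some point, it would increase from there on, contradicting $u\to0$. The other half-line is treated by reflection.\qed

\section{Proof of Theorem \ref{th:rigid}}\label{sec:rigid}

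By scaling we may assume that
\[
\textstyle\int V=-2,\qquad L=\eps\le\eps_0(K),\qquad|V|\le K/\eps.
\]
Implicit constants in this section depend only on $K$, unless stated otherwise. Let $\PP$ be stationary.

\subsection{A priori bounds}

\begin{lemma}\label{lem:apriori}
If $\eps$ is small, then $\|u\|_{H^1}\le K_0$ almost surely, where $K_0$ depends only on $K$. Moreover, $\EE(\|u_t\|_{H^1}^2+\|u\|_{H^2}^2)<\infty$.
\end{lemma}
\begin{proof}
Let $\rho=\EE n$ and $\varrho=\EE(2|u_x|^2+n^2)$. By \eqref{virial}, $(\varrho-\frac12\rho''+V\rho)'=V\rho'$. Thus $\sigma:=\varrho-\frac12\rho''$ is constant on each side of $[-\eps,\eps]$. The constants vanish because $\rho,\varrho\in L^1$. Hence $\rho''\in L^1$, $\int\varrho=\int\sigma$, and
\[
\|\varrho\|_{L^1}+\|\rho'\|_{L^\infty}\lesssim\|\sigma\|_{L^1}\lesssim\|\rho\|_{L^\infty}+\eps\|\rho'\|_{L^\infty}.
\]
For small $\eps$ the last term is absorbed. The resulting bound on $\rho'$ gives
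\[
\|\rho\|_{L^\infty}^2\lesssim\int\rho^2\le\int\varrho\lesssim\|\rho\|_{L^\infty}.
\]
So $\rho\lesssim1$. Together with \eqref{bound}, this yields $\EE M\le C$ and $\EE E\le C$. The same bounds hold for $\PP$ conditioned on any invariant set of positive measure. As $M$ and $E$ are conserved, they are at most $C$ almost surely. Since $\int|V|n\le2K\|u\|\|u_x\|$, the first assertion follows.

For the second we allow constants to depend on $\eps$. The difference $f=u(t+h)-u(t)$ satisfies $|if_t+f_{xx}|\lesssim(1+x^2)^{-1}|f|$ by \eqref{bound}. Take expectations in \eqref{virial} with bounded weights that approximate $\phi=x$. This gives $\EE\|f\|_{H^1}^2\lesssim\EE\|f\|^2$. By interpolation, $\EE\|f\|_{H^1}^2\lesssim\EE\|f\|_{H^{-1}}^2\lesssim h^2$. This bounds $u_t$, and the equation then bounds $u_{xx}$.
\end{proof}

Put $y=|x|+x_0$. If first $x_0=x_0(K)>0$ and then $\eps$ are small, the bounds $|u|\le K_0$ and \eqref{bound} imply that almost surely
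\begin{equation}\label{ny}
n\le\tfrac98\,y^{-2}\quad\text{on }\RR.
\end{equation}

\subsection{A coercive virial estimate}
Let
\[
\|f\|_X^2=\int y^{1/2}|f_x|^2+y^{-3/2}|f|^2\,dx,\qquad\|F\|_*=\|y^{5/4}F\|.
\]

\begin{lemma}\label{lem:coercive}
Let $f,F,\mathcal V$ be functions of $u(t)$, with $\EE(\|f\|_{H^1}^2+\|y^{3/2}F\|^2)<\infty$, such that
\[
if_t+f_{xx}=\mathcal Vf+c|f|^2f+Uf+F.
\]
Suppose that $c\ge0$ is constant, that $U$ is real with $|U|\le(K/\eps)\one_{|x|\le\eps}$, and that $\mathcal V(x,t)$ is a symmetric matrix acting on $\mathbb C=\RR^2$ with $0\le y^2\mathcal V\le7$. Then, for small $\eps$,
\[
\EE\|f\|_X^2\lesssim\EE|f(0)|^2+\EE\|F\|_*^2.
\]
\end{lemma}
\begin{proof}
Let $\phi=\operatorname{sgn}(x)(y^{3/2}-x_0^{3/2})$. Use \eqref{virial} with odd weights whose derivatives are $\phi'\chi(x/R)$, where $\chi$ is a cutoff decreasing in $|x|$. Take expectations and let $R\to\infty$. The terms $\phi'(2|f_x|^2+\frac c2|f|^4)$ converge monotonically, and the others converge by domination. So the right-hand side of \eqref{virial} with the weight $\phi$ has expectation zero, and $\EE\|f\|_X^2<\infty$.

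The quartic term is nonnegative. The terms containing $U$ and $F$ are bounded by
\[
C\big(|f(0)|^2+\eps^{1/2}\|f\|_X^2+\|F\|_*\|f\|_X\big).
\]
To the remaining terms on $x>0$ add $-2(y^{-1/2}|f|^2)_x$, whose integral is $O(|f(0)|^2)$. At each point, diagonalize $y^2\mathcal V$. Let $Y\in[0,7]$ be an eigenvalue, let $s,s'$ be the corresponding components of $f,yf_x$, and put $\vartheta=\phi y^{-3/2}\in[0,1]$. The contribution of this component is $y^{-3/2}$ times
\[
3s'^2+(2\vartheta Y-\tfrac{13}4)ss'+(1+\tfrac32Y)s^2.
\]
This form is uniformly positive definite, because $(2\vartheta Y-\frac{13}4)^2<12+18Y$. By convexity it suffices to check this for $\vartheta\in\{0,1\}$ and $Y\in\{0,7\}$. The half-line $x<0$ is the same.
\end{proof}

\subsection{A family of stationary profiles}
We fold the line, writing $u_\pm(x)=u(\pm x)$, $n_\pm=|u_\pm|^2$ and $V_\pm(x)=V(\pm x)$ for $x\ge0$. For a ground state, we want to express $-Q_\pm'/Q_\pm$, $Q_+/Q_-$ and the frequency as functions of $x$, $S=Q_+^2+Q_-^2$ and $N=\int_0^xS$. The next lemma constructs such functions on the whole rectangle $\mathcal B=[0,2K_0^2]\times[0,K_0^2]$ of values $(S,N)$.

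\begin{lemma}\label{lem:family}
For small $\eps$ there are real functions $A_\pm,\Lambda,\Omega$ on $[0,\infty)\times\mathcal B$, Lipschitz in $x$ and smooth in $(S,N)$, with the following properties. Put
\[
\nu_+=\frac{\Lambda^2S}{1+\Lambda^2},\qquad\nu_-=\frac S{1+\Lambda^2},\qquad\mathcal D=\partial_x-2(A_+\nu_++A_-\nu_-)\partial_S+S\partial_N.
\]
\begin{enumerate}[$(a)$]
\item $\mathcal DA_\pm=A_\pm^2-V_\pm-\Omega-2\nu_\pm$, $\ \mathcal D\Lambda=(A_--A_+)\Lambda$, and $\mathcal D\Omega=0$.
\item If $x=N=0$, then $A_++A_-=0$ and $\Lambda=1$.
\item For $x\ge\eps$ the functions do not depend on $x$, $A_\pm^2-\nu_\pm=\Omega$, and $|A_+-A_-|\lesssim\eps S$.
\item Uniformly in $x$, with errors $O(\eps)$ in $C^2(\mathcal B)$,
\[
A_\pm\approx1-\tfrac N2+\int_x^\infty V_\pm,\qquad\Lambda\approx1,\qquad\Omega\approx(1-\tfrac N2)^2-\tfrac S2.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Regard $(a)$, together with $S'=-2(A_+\nu_++A_-\nu_-)$ and $N'=S$, as a system of ordinary differential equations for $(A_+,A_-,\Lambda,\Omega,S,N)$. It implies $\nu_\pm'=-2A_\pm\nu_\pm$. On bounded sets, its flow between two points of $[0,\eps]$ translates $A_\pm$ by $-\int V_\pm$ and fixes the other variables, up to errors $O(\eps)$ in every $C^k$.

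Fix $\Omega=\omega$ in a sufficiently large bounded interval. We seek a solution with $A_++A_-=0$, $\Lambda=1$, $N=0$ at $x=0$, and $A_\pm^2-\nu_\pm=\omega$ at $x=\eps$. Since $\int V=-2$, we have $A_\pm(\eps)=1\pm s+O(\eps)$, where $s$ is a translate of $A_+(0)$. The conditions read $(1\pm s)^2-S(0)/2-\omega=O(\eps)$. The implicit function theorem gives a solution with $s=O(\eps)$ and $S(0)=2(1-\omega)+O(\eps)$, smoothly in $\omega$.

Using the values of this solution at $x=\eps$, define $\beta(\omega)=O(\eps)$ and $P(\omega)=2+O(\eps)$ by
\[
\Lambda=\gamma+\beta A_+,\qquad\gamma=\sqrt{1+\omega\beta^2},\qquad P=A_++A_-+N.
\]
Consider the surface $\Sigma$ parametrized by $(A,\omega)$ as follows:
\begin{gather*}
A_+=A,\qquad\Omega=\omega,\qquad\Lambda=\gamma+\beta A,\qquad A_-=(\gamma A+\beta\omega)/\Lambda,\\
\nu_+=A^2-\omega,\qquad\nu_-=\nu_+/\Lambda^2,\qquad S=\nu_++\nu_-,\qquad N=P-A_+-A_-.
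\end{gather*}
Since $\gamma^2-\omega\beta^2=1$, we have $A_-^2-\nu_-=\omega$ and $A_+-A_-=\beta\nu_+/\Lambda$ on $\Sigma$. The solutions found above lie on $\Sigma$ at $x=\eps$, because the equation $A_-^2-\nu_-=\omega$ has only one root near $1$. If $A'=\omega-A^2$, then $A_\pm'=-\nu_\pm$ and $\Lambda'=-\beta\nu_+$. It follows that $\Sigma$ is invariant under the flow for $x\ge\eps$.

Transport $\Sigma$ from $\eps$ to $x\in[0,\eps]$ by the flow. For every $x$, the map $(A,\omega)\mapsto(S,N)$ differs by $O(\eps)$ from the diffeomorphism $(2(A^2-\omega),2-2A)$. So the surfaces are graphs over a neighborhood of $\mathcal B$, which gives $(a)$, $(c)$ and $(d)$. At $x=0$, the solutions found above cover the segment $N=0$ of $\mathcal B$. This gives $(b)$.
\end{proof}

\subsection{The transformed equations}
Evaluate the functions of Lemma \ref{lem:family} at $S=n_++n_-$ and $N=\int_0^xS$. Write $\alpha_\pm(x,t)$ for the resulting values of $A_\pm$. From here on, subscripts $x$ and $t$ denote total derivatives. Define
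\[
w_\pm=(u_\pm)_x+\alpha_\pm u_\pm,\qquad v=u_+-\Lambda u_-.
\]
By $(b)$, $v(0)=0$ and $w_+(0)+w_-(0)=0$. We extend $v$ as an odd function, and put $w(\pm x)=\pm w_\pm(x)$ and $\alpha(\pm x)=\pm\alpha_\pm(x)$. Then $\alpha$ is continuous and $w=u_x+\alpha u$ on $\RR$. By Lemma \ref{lem:apriori}, $v,w\in L^2(\PP;H^1)$, and the computations below are justified.

\begin{lemma}\label{lem:equations}
On the whole line,
\begin{align*}
iv_t+v_{xx}&=\mathcal Vv+\tfrac12|v|^2v+V(|x|)v+G,\\
iw_t+w_{xx}&=2nw-Vw+F,
\end{align*}
where $\mathcal V$ is symmetric, $0\le y^2\mathcal V\le7$, $\EE(\|y^{3/2}F\|^2+\|y^{3/2}G\|^2)<\infty$, and
\begin{gather*}
\|G\|_*\lesssim\eps^{1/2}(\|v\|_X+\|w\|_X),\qquad\|F\|_*\lesssim\|v\|_X+\eps^{1/2}\|w\|_X,\\
|w(0)|^2\lesssim(\|v\|_X+\eps\|w\|_X)\|w\|_X.
\end{gather*}
\end{lemma}
\begin{proof}
We work on $x\ge0$, where $|w|$ stands for $|w_+|+|w_-|$, and likewise for $|w_x|$. Put
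\begin{gather*}
m=y^{-1}+|(u_+)_x|+|(u_-)_x|,\qquad[f]=y^{-1}|f_x|+m|f|,\\
\mathcal R=\eps([v]+[w])+\one_{x\le\eps}(|v|+|w|).
\end{gather*}
We have $|v|+|w|\lesssim m$. The function $m$ is bounded in $L^2$, and $m\lesssim1/y$ for $x\ge1$ by \eqref{bound}. Hence
\begin{equation}\label{star}
\|y^{-1}[f]\|_*\lesssim\|f\|_X,\qquad\|y^{1/2}[f]\|\lesssim\|f\|_{H^1},\qquad\|y^{-1}\mathcal R\|_*\lesssim\eps^{1/2}(\|v\|_X+\|w\|_X).
\end{equation}

\emph{Derivatives of the coefficients.} Define
\[
d=n_+-\nu_+=\nu_--n_-=\frac{\re(\bar v(u_++\Lambda u_-))}{1+\Lambda^2},
\]
\[
e=2\re(\bar u_+w_++\bar u_-w_-)-2(\alpha_+-\alpha_-)d,\qquad J=\im(\bar u_+w_++\bar u_-w_-).
\]
All three vanish at $x=0$. We have $S_t=-2J_x$ and $N_t=-2J$. So for any function $H$ of $(x,S,N)$,
\begin{equation}\label{chain}
H_x=\mathcal DH+e\,\partial_SH,\qquad H_t=-2J_x\partial_SH-2J\partial_NH.
\end{equation}
Directly from the definitions,
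\begin{gather*}
|d|\lesssim|v|/y,\qquad|d_x|\lesssim[v],\qquad|J|+|J_x|\lesssim[w],\\
|e|\lesssim(|v|+|w|)/y,\qquad|e_x|\lesssim[v]+[w]+\eps^{-1}\one_{x\le\eps}|v|.
\end{gather*}
Let $H$ be $A_\pm$ or $\log\Lambda$. By Lemma \ref{lem:family}, $\partial_SH=O(\eps)$ in $C^1(\mathcal B)$ and $|\mathcal D\partial_SH|\lesssim\eps+\one_{x\le\eps}$. Therefore
\begin{equation}\label{He}
|e\,\partial_SH|+|(e\,\partial_SH)_x|\lesssim\mathcal R.
\end{equation}
With $\pi=e\,\partial_S\log\Lambda$ we have $\Lambda_x=(\alpha_--\alpha_++\pi)\Lambda$, and hence
\begin{equation}\label{vx}
w_+-\Lambda w_-=v_x+\alpha_+v+\pi\Lambda u_-.
\end{equation}
Thus $\|w_+-w_-\|_{L^2(0,1)}\lesssim\|v\|_X+\eps\|w\|_X$. Since $2w(0)=(w_+-w_-)(0)$, the trace inequality gives the bound for $w(0)$.

\emph{The equation for $w$.} Let $B=2n+V+\alpha_x-\alpha^2$ and $B_\pm(x)=B(\pm x)$. By \eqref{chain} and $(a)$,
\begin{equation}\label{B}
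B_\pm=-\Omega\pm2d+e\,\partial_SA_\pm.
\end{equation}
In particular $B$ is continuous at $0$, so $B\in H^1_{\rm loc}(\RR)$. Equation \eqref{NLS} says that $iu_t=-w_x+\alpha w+Bu$. Applying $\partial_x+\alpha$ gives the stated equation, with
\[
F=2(V+\alpha_x)w+(B_x+i\alpha_t)u.
\]
By $(c)$, $(d)$, \eqref{chain} and \eqref{He},
\begin{align*}
V_\pm+(\alpha_\pm)_x&=-n_\pm+O(|d|+\eps|e|+\one_{x\le\eps}),\\
(B_\pm)_x+i(\alpha_\pm)_t&=\tfrac12e+iJ+O([v]+\mathcal R)=\bar u_+w_++\bar u_-w_-+O([v]+\mathcal R).
\end{align*}
It follows that $y|F(\pm x)|\lesssim|\bar u_+w_+-\bar u_-w_-|+[v]+\mathcal R$. Finally, by \eqref{vx},
\[
\bar u_+w_+-\bar u_-w_-=\bar vw_++\Lambda\bar u_-(w_+-\Lambda w_-)+(\Lambda^2-1)\bar u_-w_-=O([v]+\mathcal R).
\]
The bounds for $F$ now follow from \eqref{star}.

\emph{The equation for $v$.} Let $\tilde u=\Lambda u_-$. Using the formula for $\Lambda_x$ and the definition of $B$, we compute
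\[
i\tilde u_t+\tilde u_{xx}=\Big(V_++2n_++B_--B_++\pi_x-2\alpha_+\pi+\pi^2+i\frac{\Lambda_t}\Lambda\Big)\tilde u+2\Lambda_xw_-.
\]
Here $B_--B_+=-4d+O(\mathcal R)$ and $2n_+=2|\tilde u|^2+2(1+\Lambda^2)d$. So the bracket equals $V_++2|\tilde u|^2+O(\mathcal R)$. By $(c)$, $|\Lambda_x|\lesssim\one_{x\le\eps}+\eps m/y$, so the last term is $O(\mathcal R/y)$. Subtract this equation from that for $u_+$. With $s=u_++\tilde u$,
\[
2|u_+|^2u_+-2|\tilde u|^2\tilde u=\mathcal Vv+\tfrac12|v|^2v,\qquad\mathcal Vv:=\tfrac12|s|^2v+\re(\bar sv)s.
\]
The eigenvalues of $\mathcal V$ are $\frac12|s|^2$ and $\frac32|s|^2$. By \eqref{ny}, $y^2\mathcal V\le\frac{27}4+O(\eps)\le7$. We have shown that $|G|\lesssim\mathcal R/y$. The equation extends to $\RR$ by odd reflection, since $v(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:rigid}]
By Lemmas \ref{lem:coercive} and \ref{lem:equations}, the numbers $D_v=\EE\|v\|_X^2$ and $D_w=\EE\|w\|_X^2$ are finite, and
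\[
D_v\lesssim\eps(D_v+D_w),\qquad D_w\lesssim\sqrt{D_vD_w}+D_v+\eps D_w.
\]
For small $\eps$ this forces $v=w=0$ almost surely. Then $d=e=0$. By \eqref{chain} and \eqref{B}, $B=-\omega$ is constant in $x$. The equation $w=0$ gives $u=u(0)\exp(-\int_0^x\alpha)$ and
\[
u_{xx}=(\alpha^2-\alpha_x)u=(V+\omega+2n)u.
\]
Thus $u\in\mathcal G$.
\end{proof}

\section{Long-time asymptotics}\label{sec:asym}

Let $u$ be an $H^1$ solution. Constants may now depend on $V$ and on $\sup_t\|u(t)\|_{H^1}$.

\subsection{Exterior estimates}
Choose a smooth function $\phi_1$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[4,\infty)$, with $\phi_1'>0$ on $(1,4)$ and $\sqrt{\phi_1'}$ smooth. For $R\ge R_0:=\max(1,L)$, set $\phi=\phi_1(x/R)$ and
\[
\mathcal J=\int\phi j,\qquad\mathcal E=\int\phi(|u_x|^2+n^2),\qquad\mathcal K=\int\phi_x(|u_x|^2+n^2).
\]
We let $R=R(t)$ be any Lipschitz function with $|\dot R|\le1$. Then $|\phi_t|\le4|\dot R|\phi_x$. The differential inequalities below are derived for $H^2$ solutions. The integrated inequalities that we use extend to $H^1$ solutions by continuity.

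\begin{lemma}\label{lem:monotone}
Let $k\in\{2,3\}$ and $\gamma=(k-1)/2$. Suppose that $\mathcal I(t,R)$ is bounded, that $\mathcal P(t,R)\ge0$, and that along every such path
\[
\frac d{dt}\mathcal I\ge\mathcal P-C\Big(R^{-k}+\frac{\dot R^2}R\Big).
\]
Then there is a number $\mathcal I_\infty$ such that, for all fixed $R\ge R_0$ and $\tau>0$,
\[
\limsup_{t\to\infty}|\mathcal I(t,R)-\mathcal I_\infty|\lesssim R^{-\gamma},\qquad\limsup_{t\to\infty}\int_t^{t+\tau}\mathcal P\lesssim R^{-\gamma}+\tau R^{-k}.
\]
\end{lemma}
\begin{proof}
If $t'-t$ is large, we can join $(t,R)$ to $(t',R')$ by a path with $|\dot R|=R^{-\gamma}$ which first increases and then decreases. The total error along it is $O(\min(R,R')^{-\gamma})$. Hence
\[
\limsup_{t\to\infty}\mathcal I(t,R)\le\liminf_{t\to\infty}\mathcal I(t,R')+C\min(R,R')^{-\gamma}
\]
for all $R,R'$. This gives the first assertion. The second follows by taking a constant path.
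\end{proof}

Let $\mathcal L$ be the set of weak $H^1$ limit points of $u(t)$ as $t\to\infty$. It is nonempty, weakly compact and invariant under the flow. Put $\chi_R(x)=1-\phi_1(|x|/R)$ and
\[
E_R(u)=\int\chi_R(|u_x|^2+n^2)+Vn\,dx.
\]

\begin{proposition}\label{prop:ext}
The following hold for any bounded, compactly supported $V$.
\begin{enumerate}[$(a)$]
\item $\int_{|x|>R}|U|^2\lesssim R^{-1/4}$ for all $U\in\mathcal L$.
\item $\lim_{R\to\infty}\limsup_{t\to\infty}\|u(t)\|_{L^\infty(|x|>R)}=0$.
\item There is $E_*$ such that $\limsup_{t\to\infty}|E_R(u(t))-E_*|\lesssim R^{-1/2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
By reflection it suffices to treat $x>0$.

$(a)$ From \eqref{virialu} and the Cauchy--Schwarz inequality,
\begin{equation}\label{J}
\frac d{dt}\mathcal J\ge\mathcal K-C(R^{-3}+\dot R^2/R).
\end{equation}
Apply Lemma \ref{lem:monotone} with $k=3$ and $\tau=R^2$. For large $t$, the integral of $|u_x|^2+n^2$ over $[t,t+R^2]\times[\frac32R,\frac72R]$ is $O(1)$. So the integral of $n$ over this set is $O(R^{3/2})$, and that of $|j|$ is $O(R^{3/4})$. A smooth cutoff of the mass to $[2R,3R]$ therefore has time average $O(R^{-1/2})$ and total variation $O(R^{-1/4})$ on $[t,t+R^2]$. Hence $\int_{2R}^{3R}|U|^2\lesssim R^{-1/4}$, and we sum a geometric series.

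$(b)$ Let $\mathfrak m(x)=\int_x^\infty n$, so that $\mathfrak m_t=2j$. Then
\[
-\frac d{dt}\int\phi\,\mathfrak mj=\int\phi(nT-2j^2)-\int\phi_x\mathfrak mT-\int\phi_t\mathfrak mj,
\]
and $nT-2j^2=n_x^2+n^3-\frac14(n^2)_{xx}$. After integration by parts, the right-hand side is at least $\int\phi n^3-C(\mathcal K+R^{-2}+\dot R^2/R)$. Add a large multiple of \eqref{J} and apply Lemma \ref{lem:monotone} with $k=2$. We obtain
\[
\limsup_{t\to\infty}\int_t^{t+1}\int_{4R}^\infty n^3\lesssim R^{-1/2}.
\]
This implies $(b)$, because $u$ is uniformly continuous in $(x,t)$.

$(c)$ Let $\varpi=\sqrt{\phi_x}$. Where $V=0$ we have $(|u_x|^2+n^2)_t=-(2\im(\bar u_xu_{xx})+4nj)_x$. Since $\phi_x\im(\bar u_xu_{xx})=\im(\overline{\varpi u_x}(\varpi u_x)_x)$, it follows that
\[
\Big|\frac d{dt}\mathcal E\Big|\lesssim\|\varpi u_x\|_{H^{1/2}}^2+\mathcal K.
\]
Let $\mathcal S$ be the functional of Lemma \ref{lem:smoothing}. If $C_1$ and then $C_2$ are large, both $C_1\mathcal S+C_2\mathcal J$ and $C_1\mathcal S+C_2\mathcal J+\mathcal E$ satisfy the hypothesis of Lemma \ref{lem:monotone} with $k=2$ and $\mathcal P=0$. Their difference $\mathcal E$ thus satisfies its first conclusion. Since $E$ is conserved, $(c)$ follows.
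\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
By Proposition \ref{prop:ext}$(c)$ and weak lower semicontinuity, $E(U)\le E_*$ for all $U\in\mathcal L$.

We claim that equality holds if $U\in\mathcal L\cap\mathcal G$. Let $u(t_l)\rightharpoonup U$, so that $u(t_l+s)\rightharpoonup e^{i\omega s}U$ for every $s$. Apply \eqref{virial} to $u(t_l+s)$ with the weight $\int_0^x\chi_R$, and average over $s\in[0,\tau]$. The left-hand side is $O(R/\tau)$. On the right-hand side, every term except $2\int\chi_R|u_x|^2$ converges to its value at $U$. For $U$ itself the right-hand side vanishes. Hence
\[
\limsup_{l\to\infty}\Big|\frac1\tau\int_0^\tau E_R(u(t_l+s))\,ds-E_R(U)\Big|\lesssim\frac R\tau.
\]
Letting $\tau\to\infty$, we get
\begin{equation}\label{ER}
|E_R(U)-E_*|\lesssim R^{-1/2},
\end{equation}
which proves the claim.

Now let $U\in\mathcal L$ be arbitrary. The weak closure of its orbit is a compact metrizable invariant subset of $\mathcal L$. By the Krylov--Bogolyubov theorem it carries an invariant probability measure. This is a stationary measure, because the weak and strong Borel sets of $H^1$ coincide. By Theorem \ref{th:rigid}, the orbit closure contains some $U_*\in\mathcal G$. The mass is weakly continuous on $\mathcal L$ by Proposition \ref{prop:ext}$(a)$, so $M(U)=M(U_*)$. Also $E(U)\le E_*=E(U_*)$. By (G1), $U\in\mathcal G$ and $E(U)=E_*$. By (G2),
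\[
\mathcal L\subset\{e^{i\theta}Q_+:\theta\in\RR\}
\]
for a single $Q_+$, which is a ground state or zero.

If $Q_+=0$, take $\theta=0$. Otherwise let $\theta(t)$ be a $C^1$ function equal to the argument of $\int u(t)Q_+\,dx$ for large $t$. Then $e^{-i\theta(t)}u(t)\rightharpoonup Q_+$. The convergence is locally uniform, and it is uniform on $\RR$ by Proposition \ref{prop:ext}$(b)$. By Proposition \ref{prop:ext}$(c)$ and \eqref{ER},
\[
\limsup_{t\to\infty}\int\chi_R|u_x-e^{i\theta}Q_+'|^2\lesssim R^{-1/2}.
\]
The left-hand side is nondecreasing in $R$, so it vanishes. Finally, if $Q_+$ is a ground state of frequency $\omega$, then
\[
e^{-i\theta}\frac d{dt}\int uQ_+=-ie^{-i\theta}\int u_xQ_+'+(V+2n)uQ_+\longrightarrow i\omega\int Q_+^2.
\]
Thus $\theta'(t)\to\omega$.\qed

\appendix
\section{Local smoothing outside the potential}\label{app}

We keep the notation of Section \ref{sec:asym}.

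\begin{lemma}\label{lem:smoothing}
On each ball of $H^1$ there is a functional $\mathcal S(u,R)$, continuous in $u$ and bounded uniformly in $R\ge R_0$, such that $H^2$ solutions in that ball satisfy
\[
\frac d{dt}\mathcal S\ge c\|\varpi u_x\|_{H^{1/2}}^2-C(\mathcal K+R^{-2})
\]
for some $c>0$.
\end{lemma}
\begin{proof}
Let $z\ge z_0$ be real and large, and put $f=b/a$, $h=\bar uf^2$ and $g=zf+u$. Then $|f|\le1$ and
\begin{equation}\label{fg}
f_x=g-h,\qquad g_x=zg+u_x-zh.
\end{equation}
Inverting $z-\partial_x$ gives $f=O(z^{-1})$ and $h=O(z^{-2})$ in $L^2\cap L^\infty$. It also gives $\|g\|\lesssim z^{-1}$. Pointwise, $|g|\lesssim1$ and $z^2|h|\lesssim n+|g|$.

For $x>L$, the Lax pair gives $(\bar uf)_t=i(n+(z\bar u-\bar u_x)f)_x$. Together with $j_t=-T_x$, this yields $\rho_t+\sigma_x=0$, where
\[
\rho=j+z^2\im(\bar uf)+\frac{j_x}z,\qquad\sigma=T-z^2\re\big(n+(z\bar u-\bar u_x)f\big)+\frac{T_x}z.
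\]
We write $\equiv$ for equality up to terms $e_0+\sum_{l=1}^3\partial_x^le_l$ with
\[
|e_0|\lesssim|g|^2+z^{-2}(|u_x|^2+n^2),\qquad\|e_l\|_{L^1}\lesssim z^{-2}\quad(l\ge1).
\]
We claim that
\begin{equation}\label{rhosigma}
\rho\equiv\im(\bar gg_x),\qquad\sigma\equiv2|g_x|^2+\partial_x\re\big(\bar g_x(2u_x/z-g)\big).
\end{equation}

By \eqref{fg}, $\rho_0:=j+z^2\im(\bar uf)$ equals both $j+z\im(\bar ug)$ and $\im(\bar ug_x+z\bar uh)$. Hence
\[
\rho=\im(\bar gg_x)+z\im((\bar u+\bar g)h)+(\rho_0)_x/z.
\]
Since $z^2\im(\bar uh)=\im(\bar u^2(g^2-2ug))$, the first claim follows.

Substituting $zf=g-u$ and using \eqref{fg} twice, we find
\[
\sigma-T_x/z=\re\big(\bar u_xg_x-\bar ug_{xx}+4n\bar ug-3\bar u^2g^2+2z\bar u^3f^3\big).
\]
The last two terms are $\equiv0$. Again by \eqref{fg},
\begin{gather*}
4n\re(\bar ug)\equiv-(n^2)_x/z,\qquad2\re(\bar u_xg_x)\equiv2|g_x|^2-z(|g|^2)_x,\\
\partial_x^2\re\big(\bar u(g+u_x/z)\big)=\partial_x^2\re\big(\bar u(g_x/z+h)\big)\equiv0.
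\end{gather*}
Inserting the definition of $T$, we obtain
\[
\sigma\equiv2|g_x|^2+\partial_x\big(2|u_x|^2/z+\re(\bar u_xg)-z|g|^2\big).
\]
The bracket equals $\re\big(\overline{(u_x+zg)}(2u_x/z-g)\big)$, and $u_x+zg=g_x+zh$. This proves \eqref{rhosigma}.

Next, $(z-\partial_x)(\varpi g)=-\varpi u_x+z\varpi h-\varpi_xg$, and $|\varpi_x|\lesssim R^{-3/2}$. For large $z_0$ this gives
\[
\|\varpi g\|^2+\|\varpi g_x+\partial_x(z-\partial_x)^{-1}(\varpi u_x)\|^2\lesssim z^{-2}(\mathcal K+R^{-2}).
\]
Let $\mathcal S_z=\int\phi\rho$, so that $\frac d{dt}\mathcal S_z=\int\phi_x\sigma+\phi_t\rho$. All $x$-derivatives of $\phi_x$ and $\phi_t$ are $O(R^{-2})$, while $|\phi_{xx}|\lesssim R^{-3/2}\varpi$ and $|\phi_t|\lesssim\varpi^2$. So \eqref{rhosigma} and the Cauchy--Schwarz inequality give
\[
\frac d{dt}\mathcal S_z\ge\tfrac12\|\partial_x(z-\partial_x)^{-1}(\varpi u_x)\|^2-Cz^{-2}(\mathcal K+R^{-2}).
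\]
Define $\mathcal S=\int_{z_0}^\infty\mathcal S_z\,dz$. The stated inequality follows from Plancherel's theorem, since $\int_{z_0}^\infty k^2(z^2+k^2)^{-1}dz\ge|k|-z_0$ and $\|\varpi u_x\|^2\le\mathcal K$.

It remains to check convergence. By \eqref{rhosigma}, $|\mathcal S_z|\lesssim\|g\|_{H^{1/2}}^2+z^{-2}$. By \eqref{fg},
\[
\int_Z^\infty\|g\|_{H^{1/2}}^2\,dz\lesssim\int\frac{1+|k|}{Z+|k|}\,k^2|\hat u(k)|^2\,dk+Z^{-2}.
\]
This is bounded on balls of $H^1$, and it tends to zero uniformly on compact sets as $Z\to\infty$. Each $\mathcal S_z$ is continuous on $H^1$, so $\mathcal S$ is bounded and continuous.
\end{proof}

\end{document}
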